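\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\def\F{{\sf k}}
\def\m{\mathfrak m}
\def\Z{\mathbb Z}
\def\cO{\mathcal O}
\def\cI{\mathcal I}
\def\cN{\mathcal N}
\def\Gor{\mathrm{Gor}}
\def\Def{\mathrm{Def}}
\def\Ext{\mathrm{Ext}}
\def\Hom{\mathrm{Hom}}
\def\Spec{\mathrm{Spec}\,}
\def\red{\mathrm{red}}

\title{Universality of the families $G_T$ of graded Artinian algebras in codimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

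\begin{abstract}
Let $G_T$ be the scheme parametrizing the graded Artinian quotients of $R=\F[x,y,z]$ with Hilbert function $T$. We show that these schemes satisfy Murphy's law up to nilpotents. Every reduced singularity of finite type over $\Z$ occurs on some $(G_T)_\red$, and every variety over $\overline{\mathbb Q}$ is stably birational to a component of some $G_T$. We then show that every singularity of every $G_T$ occurs already for the Hilbert function $(1,3,6,\ldots,6,3,1)$ of a generic Gorenstein algebra, in each large enough socle degree. In particular, for each prime $p$ these families have components that exist only in characteristic $p$. Three is the least possible number of variables.
\end{abstract}

\section{Introduction.}

Let $\F$ be an algebraically closed field of any characteristic, and let $T=(1,r,T_2,\ldots)$ be a finite sequence. The graded quotients of $\F[x_1,\ldots,x_r]$ with Hilbert function $T$ are the $\F$-points of a projective scheme $G_T$ over $\Z$ \cite{HS}. The Gorenstein quotients form an open subscheme $\Gor(T)$.

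In codimension $r=2$ the family $G_T$ is smooth and irreducible \cite{I2,Ev}. In codimension three the same holds for $\Gor(T)$,\footnote{Irreducibility is due to S.J.~Diesel \cite{Di}, and smoothness to J.O.~Kleppe \cite{Kl}.} and N.~Abdallah, J.~Emsalem, A.~Iarrobino and J.~Yam\'eogo \cite{AEIY} studied how far $G_T$ can differ from its Gorenstein part. They proved that $G_T$ is irreducible for $T=(1,3^k,1)$. They also found a second component for $T=H(4)$ and $T=H(5)$, where
\begin{equation}\label{Hjeq}
H(j)_i=\min(r_i,r_{j-i})\quad(0\le i\le j),\qquad r_i=\binom{i+2}{2},
\end{equation}
is the \emph{compressed} Gorenstein sequence of socle degree $j$. This suggests the following.

\medskip\noindent
{\bf Question.} Which varieties, and which singularities, occur in the families $G_T$ of codimension three? Are there restrictions when $T$ is a Gorenstein sequence?
\medskip

We will show that, up to nilpotents and free parameters, everything occurs. Call a morphism $V\to Y$ \emph{free} if it is surjective and $V$ is covered by open sets, each isomorphic over $Y$ to an open subscheme of some $\mathbb A^n_Y$. Free morphisms are smooth, and are stable under composition and base change. Our first main result is

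\begin{thm}\label{1thm}
Let $Y$ be a nonempty affine scheme of finite type over $\Z$. There are a sequence $T=(1,3,\ldots)$, an open subscheme $U\subset G_T$, a closed subscheme $U_0\subset U$ defined by a nilpotent ideal, and a free morphism $U_0\to Y$. In particular $U_\red\to Y_\red$ is free.
\end{thm}

We show this in Section \ref{univsec}, using Theorem \ref{forcethm}.

Our second main result transfers singularities, with their full scheme structure, to the sequences $H(j)$. Let $\Lambda=\F$ in characteristic zero, and let $\Lambda$ be the ring of Witt vectors of $\F$ otherwise. For a scheme $X$ over $\Z$ and $\xi\in X(\F)$, we denote by $\widehat\cO_{X,\xi}$ the complete local ring of $X\times\Spec\Lambda$ at $\xi$.

\begin{thm}\label{2thm}
Let $A$ be a nonzero graded Artinian quotient of $\F[x,y,z]$, with Hilbert function $T$. For every large enough $j$ there are $A'\in G_{H(j)}(\F)$ and $q\ge0$ such that
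\[
\widehat\cO_{G_{H(j)},A'}\cong\widehat\cO_{G_T,A}[[u_1,\ldots,u_q]].
\]
\end{thm}

We show this in Section \ref{compsec}. Together the two theorems give

\begin{cor}\label{3cor}
\begin{enumerate}[(i).]
\item Every irreducible variety over $\overline{\mathbb Q}$ or $\overline{\mathbb F}_p$ is stably birational to an irreducible component, with its reduced structure, of some $G_T$ of codimension three over that field.
\item Let $Y$ be of finite type over $\Z$ and let $\xi\in Y(\F)$. For every large enough $j$ there are $A'\in G_{H(j)}(\F)$ and $q\ge 0$ such that
\[
(\widehat\cO_{G_{H(j)},A'})_\red\cong(\widehat\cO_{Y,\xi})_\red[[u_1,\ldots,u_q]].
\]
\item For each prime $p$ and every large enough $j$, the scheme $G_{H(j)}$ has an irreducible component lying entirely in characteristic $p$. A general algebra in it has no flat graded lifting to a local domain of characteristic zero.
\end{enumerate}
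\end{cor}

\begin{proof}
For (i), choose $Y$ so that its base change to the given field is the disjoint union of the conjugates of an affine open subset of the variety, and apply Theorem \ref{1thm}. For (ii), we may assume that $Y$ is affine. Take $A\in U_0(\F)$ over $\xi$ and apply Theorem \ref{2thm}. For (iii), take $Y=\Spec\mathbb F_p$ in (ii): then $p$ is nilpotent near $A'$.
\end{proof}

R.~Vakil \cite{Va} formulated Murphy's law and proved it for many moduli spaces. D.~Erman \cite{Er} proved it for the families $G_T$ in five variables, nilpotents included. G.~Farkas, R.~Pandharipande and A.~Sammartano \cite{FPS} obtained irrational components of $G_T$ in four variables, on the way to their theorem on Hilbert schemes of points. These arguments truncate the ideal of a subscheme of $\mathbb P^{r-1}$ and inherit the geometry of its Hilbert scheme. They give nothing for $r=3$, since the Hilbert schemes of $\mathbb P^2$ are smooth and rational. For $r=3$, reducible and singular examples were known \cite{IK,RS,AEIY}.

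Our proof of Theorem \ref{1thm} starts from Mn\"ev's universality theorem for arrangements of lines. A graded ideal can record a chain of subschemes of $\mathbb P^2$. A chain can express that a point lies on a union of lines, but it has no evident way to express that the point lies on each of them. We force this by a dimension count. At a point where four or more lines meet there are so many flags of ideals that a general one cannot follow a deformation separating the lines.

The use of many subspaces between consecutive powers of a maximal ideal goes back to Iarrobino \cite{I1}; T.~Ryan and G.~Taylor \cite{RT} used flags of this kind to find reducible nested Hilbert schemes. The reduction to deformations of negative weight is J.~Jelisiejew's method \cite{Je1,Je2}; see also \cite{Sz}. The nilpotents in Theorem \ref{1thm} are really present in our construction (Remark \ref{nonredrem}), and we do not know whether they can be avoided.

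Section \ref{prelimsec} recalls the results we use. Section \ref{forcesec} contains the dimension count. In Section \ref{questsec} we answer a question of \cite{AEIY} on Betti strata and pose some problems.

\subsubsection*{Glossary of terms}
\begin{itemize}
\item $R=\F[x,y,z]$, and $S=\F_{DP}[X,Y,Z]$ is its graded dual, on which $R$ acts by contraction $\circ$.
\item $\Def_M$: the functor of graded deformations of a graded module $M$.
\item $\mathrm{Fl}(A)$: the variety of complete flags of ideals of an Artinian algebra $A$.
\item $\mathcal C_\mu$: the scheme of ordered sets of $\mu$ distinct concurrent lines in $\mathbb P^2_\Z$.
\item $\cN$: a scheme of $\mu$ lines together with a flag of finite subschemes of their union; $\cN_0\subset\cN$ is its standard locus (Definition \ref{Ndef}).
\end{itemize}

\section{Preliminaries.}\label{prelimsec}

\subsection{Arrangements of lines.}
A \emph{realization scheme} parametrizes ordered sets of distinct lines in $\mathbb P^2_\Z$ such that the determinants of prescribed triples vanish, and those of all other triples are invertible. We use Mn\"ev's theorem in the form given by L.~Lafforgue \cite[Th\'eor\`eme I.14]{Laf}; see also \cite{LV}.

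\begin{theorem}[Mn\"ev, Lafforgue]\label{mnevthm}
Let $Y$ be a nonempty affine scheme of finite type over $\Z$. There is a realization scheme $\mathcal C$ on which $\mathrm{PGL}(3)$ acts freely, such that $\mathcal C/\mathrm{PGL}(3)$ is isomorphic to an open subscheme of some $\mathbb A^n_Y$ that surjects onto $Y$.
\end{theorem}

Since the action is free, four of the lines are in general position. Hence $\mathcal C\cong\mathrm{PGL}(3)\times\mathcal C/\mathrm{PGL}(3)$, and $\mathcal C\to Y$ is free. Now add two general lines through each intersection point of the arrangement. The new realization scheme is open in a fiber product of $\mathbb P^1$-bundles over the old one, and surjects onto it. We obtain

\begin{lemma}\label{mnevlem}
There is a free morphism $\mathcal C\to Y$ from a realization scheme in which every point lying on three of the lines lies on at least four.
\end{lemma}

\subsection{Chains of subschemes as graded algebras.}
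Let $P$ be the Hilbert polynomial of a subscheme of $\mathbb P^2$, and let $t$ be at least its Gotzmann number. Gotzmann's theorem states that $W\mapsto(I(W)_t,I(W)_{t+1})$ identifies $\mathrm{Hilb}^P(\mathbb P^2_\Z)$ with the scheme of pairs $(I_t,I_{t+1})$ of codimensions $P(t),P(t+1)$ satisfying $R_1I_t\subset I_{t+1}$. Moreover, either space generates the ideal sheaf $\cI_W$ (\cite{Go}, \cite[Appendix C]{IK}, \cite[\S4]{HS}).

\begin{lemma}\label{chainlem}
The flag Hilbert scheme of chains $W_0\supset\cdots\supset W_s$ in $\mathbb P^2_\Z$, with given Hilbert polynomials $P_0,\ldots,P_s$, is isomorphic to $G_T$ for some $T=(1,3,\ldots)$.
\end{lemma}
\begin{proof}
Let $m\ge2$ exceed all the Gotzmann numbers. Put $T_t=r_t$ for $t<m$, put $T_t=P_i(t)$ for $t=m+2i$ and $t=m+2i+1$, and put $T_t=0$ for $t>m+2s+1$. The components of an ideal in degrees $m+2i$ and $m+2i+1$ then amount to a subscheme $W_i$. The remaining conditions $R_1I_{m+2i+1}\subset I_{m+2i+2}$ say that $W_i\supset W_{i+1}$.
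\end{proof}

\subsection{Deformations of graded modules.}
Let $M$ be a finitely generated graded $R$-module. For an Artinian local $\Lambda$-algebra $B$ with residue field $\F$, let $\Def_M(B)$ be the set of isomorphism classes of $B$-flat graded $B[x,y,z]$-modules $M_B$ with an identification $M_B\otimes_B\F=M$. For an Artinian $A=R/I$ with Hilbert function $T$, the functor $\Def_A$ is prorepresented by $\widehat\cO_{G_T,A}$. A smooth morphism between prorepresentable functors corresponds to a power series extension of their rings \cite[Proposition 2.5]{Sch}.

We will use two standard facts. A free resolution of $M$ lifts to one of $M_B$. Conversely, a complex of free modules lifting a resolution of $M$ resolves a deformation of $M$. In particular, deformations of a module of projective dimension one are unobstructed.

\begin{lemma}\label{trunclem}
Assume that $M/M_{>t}=M'/M'_{>t}$, and that all terms of the minimal free resolution of $M$ are generated in degrees at most $t$. Then each deformation of $M'$ agrees in degrees at most $t$ with a unique deformation of $M$.
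\end{lemma}
\begin{proof}
In the minimal resolution of $M'$, the summands generated in degrees at most $t$ form a subcomplex, which is the minimal resolution of $M$. They still form a subcomplex in any lifting, and this subcomplex resolves the required $M_B$. It is unique because its generators and relations have degrees at most $t$.
\end{proof}

\section{Flags of ideals force lines to be concurrent.}\label{forcesec}

\subsection{The dimension of $\mathrm{Fl}(A)$ in two variables.}
For a local Artinian algebra $(A,\m)$ with Hilbert function $h_i=\dim\m^i/\m^{i+1}$, set $\beta(A)=\sum_i\binom{h_i}2$. For any integer $\mu$ we have
\begin{equation}\label{betaeq}
\beta(A)=\frac{\mu-1}{2}\dim_\F A-\frac12\sum_i h_i(\mu-h_i).
\end{equation}
Part (i) below is due to F.S.~Macaulay. Part (ii) is a variant of N.~Spaltenstein's count of the flags stable under one nilpotent matrix \cite{Sp}. We include a proof valid in all characteristics.

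\begin{lemma}\label{flaglem}
Let $A=\F[[x,y]]/I$ be Artinian, where $I$ has order $\nu\ge1$.
\begin{enumerate}[(i).]
\item We have $h_i=i+1$ for $i<\nu$, and $h_i\le\nu$ for all $i$. If $A$ is a complete intersection, then $h_{i+1}\ge h_i-1$ for all $i$.
\item We have $\dim\mathrm{Fl}(A)\le\beta(A)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose coordinates so that $y^\nu$ occurs in an element of $I$. By Nakayama's lemma, $\m^{i+1}=x\m^i$ in $A$ for $i\ge\nu-1$. For these $i$ we get $h_{i+1}\le h_i$, and the kernel $K_i$ of multiplication by $x$ on $\m^i$ has dimension $h_i$. The map $y:K_i\to K_{i+1}$ has kernel $\m^i\cap\mathrm{Soc}(A)$, which has dimension at most one for a complete intersection. This proves (i), and shows that
\begin{equation}\label{soceq}
\dim(\m^i\cap\mathrm{Soc}(A))\le h_i\quad\text{for } i\ge\nu-1.
\end{equation}

We prove (ii) by induction on the length. A flag consists of a line $\langle s\rangle\subset\mathrm{Soc}(A)$ and a flag of $A/\langle s\rangle$. Consider the flags with $s\in\m^i\setminus\m^{i+1}$. Then $s$ is represented by a power series of order $i$ whose product with $x$ lies in $I$, so $i\ge\nu-1$. By \eqref{soceq} the line depends on at most $h_i-1$ parameters. Passing to $A/\langle s\rangle$ lowers $h_i$ by one and leaves the other values unchanged, so it lowers $\beta$ by exactly $h_i-1$.
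\end{proof}

For a product of local algebras, $\mathrm{Fl}$ is a finite union of copies of the product of the local flag varieties. So the bounds in (ii) add.

\subsection{The standard locus.}
For the rest of Section \ref{forcesec} fix $\mu\ge4$, and put $e=\mu^2$ and $n=\mu e$. Let
\[
h=(1,2,\ldots,\mu-1,\mu,\ldots,\mu,\mu-1,\ldots,2,1)
\]
be the Hilbert function of a graded complete intersection of degrees $(\mu,e)$ in two variables. Put $n_r=h_0+\cdots+h_{r-1}$, so that $n_r=n$ for large $r$. By \eqref{betaeq},
\begin{equation}\label{beta0eq}
\beta_0:=\sum_i\binom{h_i}2=\frac{\mu-1}2\,n-c,\qquad c=\sum_{a=1}^{\mu-1}a(\mu-a)=\frac{\mu^3-\mu}6 .
\end{equation}

\begin{definition}\label{Ndef}
Let $\cN$ be the scheme over $\Z$ parametrizing
\[
(L_1,\ldots,L_\mu;\ Z_1\subset Z_2\subset\cdots\subset Z_n),
\]
where the $L_i$ are distinct lines in $\mathbb P^2$, each $Z_i$ is finite of length $i$, and $Z_n$ is a Cartier divisor on $D=L_1+\cdots+L_\mu$. Let $p=L_1\cap L_2$, with ideal $\m_p$. The \emph{standard locus} $\cN_0\subset\cN$ is the closed subscheme defined by
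\begin{equation}\label{N0eq}
p\in L_i\ \text{ for all } i,\qquad Z_{n_r}\subset V(\m_p^r)\ \text{ for all } r\ge1.
\end{equation}
\end{definition}

\begin{lemma}\label{N0lem}
The projection $\cN_0\to\mathcal C_\mu$ is free.
\end{lemma}
\begin{proof}
Work locally on a base $\Spec B\to\mathcal C_\mu$, in affine coordinates centered at $p$. Then $D$ is defined by a binary form $f$ of degree $\mu$, and $\cO=B[x,y]/(f)$ has locally free graded pieces.

Consider a $B$-point of $\cN_0$, and let $g$ be a local equation for $Z_n$ on $D$. The schemes $Z_{n_e}\subset D\cap V(\m_p^e)$ are both flat of length $n_e$, so they are equal. Hence $g=g_e+g_{e+1}+\cdots$ with $g_i\in\cO_i$. Since $Z_n$ is supported at $p$ and has length $\mu e$, the forms $f$ and $g_e$ are coprime in every fiber. Conversely, for any such $g$ the algebra $\widehat\cO/(g)$ has associated graded algebra $\cO/(g_e)$, whose pieces are locally free of ranks $h_i$.

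It follows that $Z_{n_r}=Z_n\cap V(\m_p^r)$ for all $r$. The remaining $Z_i$ are given by an arbitrary complete flag in each graded piece of $\cO/(g_e)$.

The ideal $(g)$ has a unique generator in which $g_e$ has a chosen normalization and each $g_{e+i}$, $i\ge1$, lies in a chosen complement of $g_e\cO_i$ in $\cO_{e+i}$. These complements vanish for large $i$. So $\cN_0$ is obtained from an open subset of a projective bundle over $\mathcal C_\mu$, meeting every fiber, by taking Zariski locally trivial affine bundles and flag bundles.
\end{proof}

\subsection{A general standard flag stays standard.}
The next result must apply to every set of concurrent lines, however special their slopes, and to deformations in mixed characteristic.

\begin{theorem}\label{forcethm}
There is an open subscheme $\mathcal V\subset\cN$, all of whose points lie in $\cN_0$, such that $\mathcal V\cap\cN_0\to\mathcal C_\mu$ is surjective.
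\end{theorem}

\begin{proof}
Fix a point of $\mathcal C_\mu(\F)$. It suffices to find a point $\xi\in\cN_0(\F)$ over it such that every irreducible component of the $\Z$-scheme $\cN$ through $\xi$ lies set-theoretically in $\cN_0$.

Choose a coordinate chart $\mathbb A^2$ containing the common point of the lines. Let $\cN'$ be the $\Z$-scheme of affine lines $L_1,\ldots,L_\mu$, with $L_1$ and $L_2$ through the origin, together with flags $Z_1\subset\cdots\subset Z_n\subset D$. By translation, $\cN$ is isomorphic to $\mathbb A^2\times\cN'$ near the points in question. So we work in $\cN'$, on which $\mathbb G_m$ acts by homotheties.

The given lines are defined by a binary form $f_0$. Choose a form $g_0$ of degree $e$ coprime to $f_0$. The flags refining the $\m$-adic filtration of $\F[x,y]/(f_0,g_0)$ form a variety $\Phi$ of dimension $\beta_0$. Its points are standard, and are fixed by $\mathbb G_m$.

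Let $\mathcal E\subset\cN'(\F)$ be the set of points such that each $L_i$ is parallel to the $i$-th given line, and $Z_n=D\cap V(g)$ for some polynomial $g$ with top-degree form $g_0$. This set is constructible and $\mathbb G_m$-stable.

\medskip\noindent
{\it Step 1: $\dim\mathcal E\le\beta_0$.} Given the lines, $g|_D$ is determined by the $e$ roots of $g$ on each line. The length of $Z_n$ at a point is the total number of roots there, counted with multiplicity. Stratify $\mathcal E$ by the number $\rho$ of roots lying at smooth points of $D$. For fixed lines and fixed $\rho$, the scheme $Z_n$ depends on at most $\rho$ parameters.

At smooth points of $D$ the scheme $Z_n$ is curvilinear, so $\beta=0$ there. At the other points its local Hilbert function is bounded by the multiplicity of $D$, by Lemma \ref{flaglem}(i). There are two cases.

\smallskip\noindent
{\bf Case (a).} Some local Hilbert function of $Z_n$ takes the value $\mu$. Then the lines all pass through the origin, so they are the given lines. The local algebra there is a complete intersection of length $n-\rho$. By Lemma \ref{flaglem}(i), its Hilbert function takes each of the values $1,\ldots,\mu-1$ at least twice. By Lemma \ref{flaglem}(ii) and \eqref{betaeq}, these points form a set of dimension at most
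\[
\rho+\frac{\mu-1}2(n-\rho)-c=\beta_0-\frac{\mu-3}2\,\rho\le\beta_0 .
\]

\smallskip\noindent
{\bf Case (b).} All local Hilbert functions are at most $\mu-1$. The lines depend on at most $\mu$ parameters. Since $\mu\ge4$, these points form a set of dimension at most
\[
\mu+\rho+\frac{\mu-2}2(n-\rho)\le\mu+\frac{\mu-2}2\,n=\beta_0-\Bigl(\frac{\mu^3}2-\mu-c\Bigr)\le\beta_0 .
\]

\medskip\noindent
{\it Step 2: some $\xi\in\Phi$ is not of the form $\lim_{t\to0}t\eta$ with $\eta\in\cN'(\F)$, $\eta\ne\xi$.} Let $\mathcal E^*$ be the set of non-fixed points of $\mathcal E$. By Step 1 the boundary $\overline{\mathcal E^*}\setminus\mathcal E^*$ has dimension less than $\beta_0$. Since $\Phi$ is disjoint from $\mathcal E^*$ and has dimension $\beta_0$, we can choose $\xi\in\Phi\setminus\overline{\mathcal E^*}$.

Suppose that $\xi=\lim_{t\to0}t\eta$ with $\eta\ne\xi$. This limit replaces each ideal by its ideal of top-degree forms. So the lines of $\eta$ are parallel to the given ones, and the ideal of $Z_n$ contains a polynomial $g$ with top-degree form $g_0$. By B\'ezout's theorem $Z_n=D\cap V(g)$. Hence the orbit of $\eta$ lies in $\mathcal E^*$, which contradicts the choice of $\xi$.

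\medskip\noindent
{\it Step 3: the components through $\xi$ are standard.} For each $i$ choose monomials forming a basis of $\cO_{Z_i}$ at $\xi$. For each line choose one of $x,y$ that occurs in its equation at $\xi$, and normalize that coefficient to be $1$. These choices define a $\mathbb G_m$-stable affine open neighborhood $\Spec B$ of $\xi$ in $\cN'$. Write $B=\bigoplus_{w\in\Z}B_w$, where $b(t\eta)=t^wb(\eta)$ for $b\in B_w$. All functions of nonzero weight vanish at $\xi$.

Let $\overline B$ be the graded domain defining a component through $\xi$. We claim that $\overline B_w=0$ for $w>0$. Otherwise
\[
\mathrm{Proj}\Bigl(\bigoplus_{w\ge0}\overline B_w\Bigr)\longrightarrow\Spec\overline B_0
\]
is dominant. It is projective, since the graded ring is finitely generated, so it is surjective. A point over the image of $\xi$ lifts to a $\F$-point $\eta$ of $\Spec\overline B$ that agrees with $\xi$ on $\overline B_0$, and at which some $b$ of positive weight is nonzero. If $a$ has negative weight, then some product $a^ib^l$ with $i,l>0$ has weight zero. It vanishes at $\xi$, hence at $\eta$, so $a(\eta)=0$. Therefore $\lim_{t\to0}t\eta=\xi$, contradicting Step 2. This proves the claim.

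The constant term of each line has weight one. The chosen basis of $\cO_{Z_{n_r}}$ consists of monomials of degree less than $r$, so the coordinates of a monomial of degree $r$ in this basis have positive weight. By the claim, all these functions vanish on every component through $\xi$. Their vanishing is exactly \eqref{N0eq}.
\end{proof}

\section{Every scheme occurs in some $G_T$, up to nilpotents.}\label{univsec}

We first show that a chain of subschemes can record that a curve is a union of lines. Let $\mathcal P$ be the scheme over $\Z$ parametrizing $d$ distinct lines $L_1,\ldots,L_d$ and a flag $Z_1\subset\cdots\subset Z_m=Z$, where $Z_i$ has length $i$, and $Z$ is a Cartier divisor on $D=\sum L_i$ with a prescribed degree on each line.

\begin{lemma}\label{Plem}
The scheme $\mathcal P$ is isomorphic to an open subscheme of some $G_T$ with $T=(1,3,\ldots)$.
\end{lemma}
\begin{proof}
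Define a chain $D=W_0\supset W_1\supset\cdots\supset W_d=Z$ by
\begin{equation}\label{Weq}
\cI_{W_i}=\cI_D+\cI_{L_{i+1}}\cdots\cI_{L_d}\,\cI_Z .
\end{equation}
Since $\cI_Z/\cI_D=\cO_D(-Z)$ is invertible, we have $\cI_{W_i}/\cI_{W_{i-1}}\cong\cO_D(-Z)\otimes\cO_{L_i}(i-d)$ locally on the base. So the $W_i$ are flat, with fixed Hilbert polynomials. Appending the $Z_i$ gives a morphism from $\mathcal P$ to a flag Hilbert scheme.

In that flag Hilbert scheme, consider the open set where, in each fiber, the sheaves $\cI_{W_i}/\cI_{W_{i-1}}$ are line bundles on distinct lines and $Z$ is Cartier on $W_0$. The resolution $0\to\cO(a-1)\to\cO(a)$ of a line bundle on a line lifts locally in flat families. So these sheaves are line bundles on families of lines $L_i$.

The product of the $\cI_{L_i}$ annihilates the invertible $\cO_{W_0}$-module $\cI_Z/\cI_{W_0}$. Hence $W_0\subset\sum L_i$, and equality holds because the Hilbert polynomials agree. In the same way, the right side of \eqref{Weq} is contained in $\cI_{W_i}$, and so equals it. This gives an inverse morphism on the open set. Now apply Lemma \ref{chainlem}.
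\end{proof}

\begin{proof}[Proof of Theorem \ref{1thm}]
Take $\mathcal C\to Y$ as in Lemma \ref{mnevlem}, with $d$ lines. Let $\alpha$ run over the points of the arrangement that lie on $\mu_\alpha\ge4$ lines. We regard $\alpha$ also as the set of indices of those lines. Let $\mathcal L$ be the scheme of $d$ distinct lines such that no triple is concurrent unless it is contained in some $\alpha$. Then $\mathcal C\subset\mathcal L$ is the closed subscheme where, for each $\alpha$, the lines of $\alpha$ are concurrent.

For each $\alpha$ take the open scheme $\mathcal V$ of Theorem \ref{forcethm} with $\mu=\mu_\alpha$, and pull it back to $\mathcal L$ along the projection to the lines of $\alpha$. Let $U$ be the fiber product over $\mathcal L$ of these pullbacks. Define $U_0\subset U$ in the same way, using $\mathcal V\cap\cN_0$.

By Theorem \ref{forcethm}, $U_0$ and $U$ have the same points, so $U_0$ is defined by a nilpotent ideal. The map $U_0\to\mathcal L$ factors through $\mathcal C$, and $U_0\to\mathcal C$ is free by Lemma \ref{N0lem} and Theorem \ref{forcethm}. Hence $U_0\to Y$ is free.

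At each point of $U$ the flags for the different $\alpha$ are supported at distinct points, and the flag for $\alpha$ meets no line outside $\alpha$. Order the $\alpha$ and concatenate the flags. This defines a morphism $U\to\mathcal P$, where the degree of $Z$ on $L_i$ is $\sum_{\alpha\ni i}\mu_\alpha^2$.

This morphism is an open immersion. Indeed, it is an open condition on $\mathcal P$ that the consecutive segments of the flag have disjoint supports, and that segment $\alpha$ avoids the lines outside $\alpha$. Under this condition the flag splits uniquely into flags as in Definition \ref{Ndef}, one for each $\alpha$, and it is again an open condition that these lie in $\mathcal V$. Lemma \ref{Plem} completes the proof.
\end{proof}

\begin{remark}\label{nonredrem}
At any $\F$-point of $U$ we can move $Z_1$ to first order inside $Z_2$, keeping all other data fixed. This vector is not tangent to $U_0$, on which $Z_1$ is determined by the lines. So $U_\F$ is nowhere reduced. Nilpotents of this kind were observed on nested Hilbert schemes in \cite{GGGL}.
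\end{remark}

\section{The compressed Gorenstein sequences $H(j)$.}\label{compsec}

We now prove Theorem \ref{2thm}. Let $A=R/I$ have socle degree $s$. We will construct graded modules $G$ and $N$, an algebra $A'$, and smooth morphisms
\begin{equation}\label{smootheq}
\Def_{A'}\longrightarrow\Def_N\longrightarrow\Def_G\longrightarrow\Def_A .
\end{equation}
The module $N$ will have the Hilbert function of $R$. It will take the place of $R\circ F$ in the upper half of the inverse system of a generic form $F$.

\subsection{From $A$ to a Cohen--Macaulay module of dimension one.}

\begin{proposition}\label{Gprop}
There is a graded Cohen--Macaulay $R$-module $G$ of dimension one such that
\begin{enumerate}[(i).]
\item $G$ contains $R/I_Z$ with finite colength, for a reduced finite set $Z\subset\mathbb P^2$;
\item $G$ has the Hilbert function of $R/J$, for the saturated ideal $J$ of a finite scheme disjoint from $Z$;
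\item there is a smooth morphism $\Def_G\to\Def_A$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $a=s+4$, $n=2\max_i T_i$ and $b=(n+1)a$. Let
\[
\phi:R(-a)^{n+1}\longrightarrow R^n
\]
be a bidiagonal matrix whose $2n$ nonzero entries are products of $a$ general linear forms. Its maximal minors define a reduced finite set $Z$. The module $\omega=\mathrm{coker}\,\phi$ has the dual Hilbert--Burch resolution
\begin{equation}\label{omegaeq}
0\to R(-b)\to R(-a)^{n+1}\to R^n\to\omega\to0 .
\end{equation}
Since $A_a=0$, projection to the first coordinate induces a surjection $\omega\to A$. Its kernel $E$ is Cohen--Macaulay of dimension one. We set $G=\Ext^2_R(E,R(-b))$.

\smallskip\noindent
{\it Proof of (i).} Dualizing $0\to E\to\omega\to A\to0$ gives the exact sequence
\[
0\to R/I_Z\to G\to\Ext^3_R(A,R(-b))\to0 .
\]

\smallskip\noindent
{\it Proof of (ii).} By this sequence, $H(G)_t=H(R/I_Z)_t+T_{b-3-t}$. The second difference of the first term is $1$ for $0\le t<na$, is $-n$ for $na\le t<b$, and is zero afterwards. The second difference of the second term vanishes outside $na<t<b$, and has absolute value at most $n$.

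Thus $\Delta H(G)$ begins $(1,2,\ldots,na)$ and then decreases weakly to zero. It is therefore the Hilbert function of an Artinian quotient of $\F[x,y]$. Let $J$ be the extension of the corresponding ideal to $R$, after a general change of coordinates.

\smallskip\noindent
{\it Proof of (iii).} Dualizing resolutions gives $\Def_G\cong\Def_E$. Let
\[
\Omega=\ker(R^n\to A)=I\oplus R^{n-1},
\]
so that $E=\Omega/\mathrm{im}\,\phi$. The modules $E$ and $\Omega$ agree in degrees at most $s+3$, and the resolution of $\Omega$ is generated in those degrees. By Lemma \ref{trunclem}, a deformation $E_B$ determines a deformation $\Omega_B$ and a surjection $\Omega_B\to E_B$.

We have $\Ext^1_R(\Omega,R)=\Ext^2_R(A,R)=0$. So the dual of $\Omega_B$ is flat over $B$ and reduces to $\Omega^\vee=R^n$; hence it is free. The canonical map $\Omega_B\to\Omega_B^{\vee\vee}$ lifts the inclusion $\Omega\subset R^n$. It is therefore injective, and its cokernel is a deformation $A_B$ of $A$. This defines $\Def_E\to\Def_A$.

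The kernel of $\Omega_B\to E_B$ is flat and reduces to $\mathrm{im}\,\phi$, so it is the image of a lifting $\phi_B$ of $\phi$. Thus
\[
E_B=\ker(\mathrm{coker}\,\phi_B\to A_B).
\]
Now let $B'\to B$ be surjective and let $A_{B'}$ lift $A_B$. Lift the $n$ generators of $A_B$, and lift the matrix $\phi_B$ arbitrarily. The module $\mathrm{coker}\,\phi_{B'}$ is flat, because the maximal minors of $\phi_{B'}$ lift \eqref{omegaeq}. It maps onto $A_{B'}$, because $A_{B'}$ vanishes in degree $a$. The kernel is a lifting of $E_B$ that induces $A_{B'}$. This proves smoothness.
\end{proof}

\subsection{A module with the Hilbert function of $R$.}
Put $N=G\oplus J$. By Proposition \ref{Gprop}(ii), $\dim N_t=r_t$ for $t\ge0$, and $N_t=0$ for $t<0$.

\begin{lemma}\label{Nlem}
There is a smooth morphism $\Def_N\to\Def_G$.
\end{lemma}
\begin{proof}
The module $J$ has depth two at the irrelevant ideal, and is free at every other prime in the support of $G$. Hence $\Hom_R(G,J)=\Ext^1_R(G,J)=0$. In degree zero these are the tangent and obstruction spaces for lifting the submodule $G\subset N$. So every deformation $N_B$ fits in a unique exact sequence of deformations
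\[
0\to G_B\to N_B\to J_B\to0 .
\]
This defines the morphism.

Choose a free resolution $0\to F_1\to F_0\to J_B\to0$. Then $N_B$ is the cokernel of a map $F_1\to F_0\oplus G_B$. Given a lifting $G_{B'}$ of $G_B$, lift both components of this map. The cokernel of the lifted map is a lifting of $N_B$ that induces $G_{B'}$.
\end{proof}

\subsection{From $N$ to an algebra of Hilbert function $H(j)$.}

\begin{proof}[Proof of Theorem \ref{2thm}]
Put $\tau=\lfloor(j-1)/2\rfloor$. We take $j$ so large that the resolution of $N$ is generated in degrees at most $\tau$, that $G_t=(R/I_Z)_t$ for $t\ge\tau$, and that $|Z|\le\tau+2$.

By \eqref{Hjeq}, an ideal in $G_{H(j)}$ is zero in degrees below $j-\tau$. Passing to inverse systems, a $B$-point of $G_{H(j)}$ is therefore the same as a collection of direct summands
\begin{equation}\label{inveq}
V_t\subset S_{j-t}\otimes B\ \text{ of rank } r_t\quad(0\le t\le\tau),\qquad R_1\circ V_t\subset V_{t+1}\quad(t<\tau).
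\end{equation}
A linear form $\varphi$ on $N_j$ defines compatible maps $N_t\to S_{j-t}=R_{j-t}^*$, by the pairing $(v,w)\mapsto\varphi(wv)$.

We claim that for some $\varphi$ these maps are injective for all $t\le\tau$. Since $N$ has a linear nonzerodivisor, it suffices to treat $t=\tau$. Let $\Gamma$ be a general set of $r_\tau$ points. It lies on no curve of degree $\tau$. Since $|Z|\le\tau+2=r_{\tau+1}-r_\tau$, the set $Z\cup\Gamma$ imposes independent conditions on forms of degree $\tau+1$, and hence on forms of degree $j-\tau$. Choose coordinates for these points, and set
\[
\varphi(g,f)=\sum_{p\in Z}g(p)+\sum_{p\in\Gamma}f(p)\qquad\text{for } (g,f)\in G_j\oplus J_j .
\]
If $(g,f)\in N_\tau$ pairs to zero with $R_{j-\tau}$, then $g$ vanishes on $Z$ and $f$ vanishes on $\Gamma$. So $g=f=0$, which proves the claim. The images of the $N_t$ satisfy \eqref{inveq}, and define our algebra $A'$.

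A deformation of $A'$ over $B$ gives a deformation $\bigoplus V_t$ of $N/N_{>\tau}$. By Lemma \ref{trunclem} this is the truncation of a unique deformation $N_B$. This defines $\Def_{A'}\to\Def_N$.

Since $N_B$ has generators and relations in degrees at most $\tau$, the inclusions \eqref{inveq} extend to a homomorphism $N_B\to S\otimes B$. They are therefore induced by its component $\varphi_B:(N_B)_j\to S_0\otimes B=B$. Given a lifting $N_{B'}$, we may lift $\varphi_B$, because $(N_{B'})_j$ is free. The induced maps are split injective for $t\le\tau$, since they are injective over $\F$. Their images lift the given deformation of $A'$. So $\Def_{A'}\to\Def_N$ is smooth.

With Proposition \ref{Gprop} and Lemma \ref{Nlem} we now have \eqref{smootheq}. The composite is a smooth morphism of prorepresentable functors, which is the assertion of the Theorem.
\end{proof}

\subsection{Questions and Problems.}\label{questsec}

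The authors of \cite{AEIY} ask whether the Betti strata of $G_T$ have the \emph{frontier property} for Gorenstein sequences $T$ of codimension three: is the closure of a stratum a union of strata? This fails already for $H(4)$.

\begin{example}
Let $T=(1,3,6,3,1)$. Following \cite{AEIY}, let $U_T$ be the family of algebras whose inverse system is spanned in degree four by a divided power $L^{[4]}$. Such an algebra is given by $L$ and a three-dimensional space $\mathcal B\subset S_3$ containing $L^{[3]}$. So $U_T$ is irreducible of dimension $16$, while $\dim\Gor(T)=14$.

Consider the open subset $U_T^\circ$ where
\[
R_1\circ\mathcal B=S_2\qquad\text{and}\qquad\{F\in S_4\mid R_1\circ F\subset\mathcal B\}=\langle L^{[4]}\rangle .
\]
There the ideal has seven cubic generators and one quintic generator, and the socle has degrees $3,3,4$. Together with $T$ these data determine the Betti table, so $U_T^\circ$ lies in one Betti stratum.

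For $t\ne0$ the form $Z^4+t(X^3Z+Y^3Z+X^2Y^2)$, written in divided powers, defines an algebra in $\Gor(T)$. Its limit at $t=0$ has $L=Z$ and
\[
\mathcal B=\langle Z^3,\ X^2Z+XY^2,\ Y^2Z+X^2Y\rangle .
\]
Here $R_1\circ\mathcal B$ contains $Z^2,XY,X^2,Y^2,XZ+Y^2,YZ+X^2$, so it equals $S_2$. If $x\circ F$, $y\circ F$ and $z\circ F$ lie in $\mathcal B$, then equating the mixed second contractions gives $x\circ F=y\circ F=0$. So the limit lies in $U_T^\circ$.

Thus $\overline{\Gor(T)}$, the closure of the generic Gorenstein Betti stratum, meets a stratum that it does not contain.
\end{example}

\begin{question}
Can one take $U_0=U$ in Theorem \ref{1thm}? For example, does some $G_T$ of codimension three have a generically reduced component lying entirely in characteristic $p$? By Theorem \ref{2thm}, it suffices to decide the second question for $T=H(j)$.
\end{question}

\begin{question}
Which singularities occur on the single component $\overline{\Gor(H(j))}$?
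\end{question}

\end{document}
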